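\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bP}{\mathbf{P}}

\title{Exactness of the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

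\begin{document}

\begin{abstract}
The isomorphisms between dense open subsets of an algebraic variety form an inverse semigroup, whose maximal group image is the group of birational transformations of the variety. We prove that, for a surface over an arbitrary field, every countable group of birational transformations has finite decomposition complexity. In particular, the plane Cremona group is exact, and its countable subgroups have property A and satisfy the Novikov conjecture.

We also bound the asymptotic dimension of a subgroup of the Cremona group in terms of its subgroups without loxodromic elements. For instance, purely loxodromic subgroups have asymptotic dimension at most $10$. Finally, we deduce that finitely generated inverse semigroups of partial isomorphisms of a surface have nuclear uniform Roe algebras.
\end{abstract}
\maketitle

\section{Introduction}\label{sec_intro}
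A countable and discrete group $\Gamma$ can be well behaved at infinity in several senses. We will be concerned with the following two:
\begin{itemize}
\item $\Gamma$ is \textit{exact} if its reduced C*-algebra is exact. Equivalently, $\Gamma$ has Yu's property A, or its uniform Roe algebra is nuclear (see~\cite{Oz00} and~\cite[Chapter~5]{BO08}). Exact groups coarsely embed into a Hilbert space and satisfy the Novikov conjecture~\cite{Hi00}.
\item $\Gamma$ has \textit{finite decomposition complexity}, or FDC, if it can be cut into bounded pieces by a recursive procedure (see Definition~\ref{def_fdc}). This condition generalizes finite asymptotic dimension. It implies exactness, as well as the stable Borel conjecture~\cite{GTY12,GTY13}.
\end{itemize}
Gromov~\cite{G03} and Osajda~\cite{Os20} constructed groups that are not exact, and a basic problem of the subject is to decide exactness for the groups that arise in geometry. The model result is due to Guentner, Higson and Weinberger~\cite{GHW05} and, in the form below, to Guentner, Tessera and Yu~\cite{GTY12}.
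\begin{theorem}\label{thm_linear}
Let $k$ be a field. Every countable subgroup of $\mathrm{GL}_n(k)$ has FDC, and is therefore exact.
\end{theorem}
Exactness is also known for mapping class groups~\cite{Ha09,Ki08}, for outer automorphism groups of free groups~\cite{BGH22} and, by recent work, for CAT(0) groups~\cite{P26}.

The same problem governs a large class of inverse semigroups. Lled\'o and Mart\'inez~\cite{LM21} attach to an inverse semigroup $S$ the disjoint union $\Lambda_S$ of its Sch\"utzenberger graphs. When $S$ is finitely generated and E-unitary, they show that $\Lambda_S$ has property A precisely when the maximal group image of $S$ does (see also~\cite{A16}). A classical source of E-unitary inverse semigroups is algebraic geometry. The isomorphisms between dense open subsets of a variety $X$ form one, and its maximal group image is the group $\Bir(X)$ of birational transformations of $X$. For curves this group is covered by Theorem~\ref{thm_linear} or is virtually abelian. The first essentially non-linear case is the \textit{plane Cremona group}
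\[
\Cr_2(k):=\Bir(\mathbb{P}^2_k)\cong\Aut\big(k(x,y)/k\big).
\]

The usual permanence results do not reach this group. Over $\mathbb{C}$ it has finitely generated subgroups that are not linear over any field~\cite{Co17}, and it is not a non-trivial amalgam (see Cornulier's appendix to~\cite{CL13}). It acts on a hyperbolic space~\cite{C11} and on a CAT(0) cube complex~\cite{LU21}, but both are infinite dimensional, and Osajda's non-exact groups act properly on spaces of both kinds. We are not aware of an earlier proof that finitely generated subgroups of $\Cr_2(\mathbb{C})$ coarsely embed into a Hilbert space. Our main result extends Theorem~\ref{thm_linear} to the birational geometry of all surfaces.
\begin{introtheorem}\label{introthm_fdc}
Let $X$ be a variety of dimension at most $2$ over a field $k$. Then every countable subgroup of $\Bir(X)$ has finite decomposition complexity. In particular, the discrete group $\Cr_2(k)$ is exact.
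\end{introtheorem}

One cannot replace FDC by finite asymptotic dimension, since $\mathrm{PGL}_3(\mathbb{C})$ already contains $\mathbb{Z}\wr\mathbb{Z}$. Nevertheless, large asymptotic dimension always comes from subgroups with simple dynamics. Recall that $g\in\Cr_2(k)$ is \textit{loxodromic} if the degrees of its iterates grow exponentially.
\begin{introtheorem}\label{introthm_asdim}
Let $\Gamma\subset\Cr_2(k)$ be a countable subgroup. Suppose that every subgroup of $\Gamma$ without loxodromic elements has asymptotic dimension at most $n$. Then $\asdim\Gamma\leq n+10$. In particular, $\asdim\Gamma\leq 10$ if all non-trivial elements of $\Gamma$ are loxodromic.
\end{introtheorem}
The dimension of a closed aspherical manifold is at most the asymptotic dimension of its fundamental group (cf.~\cite{G93,BD08}). Hence, in dimension greater than $10$, such a group has no purely loxodromic embedding into $\Cr_2(k)$. Returning to inverse semigroups, we obtain the following.
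\begin{introtheorem}\label{introthm_invsem}
Let $S$ be a finitely generated inverse semigroup of isomorphisms between dense open subsets of a variety of dimension at most $2$. Then:
\begin{enumerate}
\item The Sch\"utzenberger graphs of $S$ form a family with FDC, and $\Lambda_S$ has property A.
\item The C*-algebra $C_u^*(\Lambda_S)$ is nuclear, and $C_r^*(S)$ is exact.
\end{enumerate}
\end{introtheorem}

The proofs use the action of $\Cr_2(k)$ on the Picard--Manin lattice~\cite{Ma86,C11} and the fact, exploited by Blanc and Cantat~\cite{BC16}, that it factors through an infinite Weyl group. This Weyl group has infinitely many fundamental weights. Our key observation is that on the convex hull of the orbit of the class of a line, one of the first ten weights always has a coefficient bounded away from zero (see Proposition~\ref{prop_isolated}). This serves as a substitute for finite dimensionality. The closest earlier work on this convex set is Lonjou's study of its Voronoi tessellation~\cite{Lo19}. We cover annuli by looking back along geodesics, as is done for hyperbolic groups and curve graphs in~\cite{G93,Ro05,BF08}. The combination of a fibering theorem with an inductive use of unions follows Osin's treatment of relatively hyperbolic groups~\cite{Osi05}.

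Section~\ref{sec_families} collects the coarse geometric results that we need. Section~\ref{sec_weyl} introduces the Weyl group and proves the estimate on its weights. In Section~\ref{sec_large} we reduce the large scale geometry of a group acting through the Weyl group to that of its stabilizers. These three sections involve no algebraic geometry. Section~\ref{sec_bir} analyzes the stabilizers in the Cremona group and proves the three theorems.

\textbf{Conventions:} All groups are discrete. Countable groups carry a proper left invariant metric, which is unique up to coarse equivalence, and for finitely generated groups we use a word metric. The stabilizer of a point $c$ in $\Gamma$ is $\Gamma_c$, and $B_R(x)$ denotes a closed ball. A variety is an integral separated scheme of finite type over a field. We put $\mathbb{N}=\{1,2,\dots\}$.

\section{Metric families and decompositions}\label{sec_families}
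This section fixes the terminology for the two coarse invariants that we study, and states their permanence properties. A \textit{metric family} is a collection of metric spaces, and it is \textit{bounded} if their diameters are uniformly bounded. Subsets of a metric space are \textit{$r$-disjoint} if points in different subsets are at distance greater than $r$.
\begin{definition}\label{def_fdc}
A metric family $\cX$ \textit{$(n,r)$-decomposes} over a family $\mathcal{Y}$ if every $X\in\cX$ is a union of $n+1$ subspaces, each of which is an $r$-disjoint union of members of $\mathcal{Y}$.
\begin{enumerate}
\item We write $\asdim\cX\leq n$ if, for every $r$, the family $\cX$ $(n,r)$-decomposes over some bounded family.
\item The families with \textit{FDC} form the smallest class that contains the bounded families, and that contains $\cX$ whenever, for every $r$, the family $\cX$ $(1,r)$-decomposes over some family in the class.
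\end{enumerate}
A metric space is regarded as a family with one member.
\end{definition}

For the next two theorems we refer to~\cite{GTY13}, \cite[Section~6]{Gu14} and~\cite{BD08}. The inequality in Theorem~\ref{thm_perm}~(\ref{perm_fib}) is the Hurewicz theorem of~\cite{BDLM08}.
\begin{theorem}\label{thm_perm}
Let $\bP$ stand either for FDC or for the property $\asdim\leq n$.
\begin{enumerate}
\item\label{perm_sub} $\bP$ is invariant under coarse equivalence, and passes to families of subspaces. A finite family has $\bP$ if each of its members does.
\item\label{perm_union} Suppose that each $X\in\cX$ is a union of subspaces $X_i$, and that the family of all the $X_i$ has $\bP$. Suppose also that for every $r$ there are subspaces $X(r)\subset X$ such that $\{X(r)\}_{X\in\cX}$ has $\bP$ and the sets $X_i\setminus X(r)$ are $r$-disjoint in $X$. Then $\cX$ has $\bP$.
\item\label{perm_fib} Let $\phi_X\colon X\to Y$, for $X\in\cX$, be maps with a common Lipschitz constant. Suppose that for every $R$ the family $\{\phi_X^{-1}(B_R(y))\}_{X\in\cX,\,y\in Y}$ has $\bP$. If $\bP$ is FDC and $Y$ has FDC, then so does $\cX$. If $\bP$ is $\asdim\leq n$, then $\asdim X\leq n+\asdim Y$ for all $X\in\cX$.
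\item\label{perm_fad} Every metric space of finite asymptotic dimension has FDC.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm_groups}
A countable group has FDC (resp.\ $\asdim\leq n$) if and only if all its finitely generated subgroups do. The class of countable groups with FDC contains the abelian ones, and is closed under extensions and finite index overgroups. All its members are exact.
\end{theorem}

\section{The infinite Weyl group}\label{sec_weyl}
We now describe, in abstract terms, the lattice on which the Cremona group acts. The material in Subsection~\ref{sec_roots} is classical (cf.~\cite{Ma86,BC16}), and we include the short proofs.

\subsection{Roots and weights}\label{sec_roots}
Let $\cZ$ be the free abelian group with basis $\ell,e_1,e_2,\dots$, and put $\cZ_\mathbb{R}:=\cZ\otimes\mathbb{R}$. We call the elements of $\cZ$ \textit{classes}. Consider the symmetric bilinear form for which this basis is orthogonal, $\ell^2=1$ and $e_p^2=-1$. For $x=d\ell-\sum_p m_pe_p$ we have $m_p=x\cdot e_p$, and we put
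\[
\deg x:=x\cdot\ell=d\qquad\text{and}\qquad\omega(x):=3d-\sum_p m_p.
\]
The \textit{positive cone} is $\cQ:=\{x\in\cZ_\mathbb{R}\mid x^2\geq0\text{ and }\deg x>0\}$. For $a,b\in\cQ$ let
\[
\rho(a,b):=\Big(\frac{a\cdot b}{\deg a\,\deg b}\Big)^{1/2}.
\]
\begin{lemma}\label{lemma_cone}
Let $a,b,c,x\in\cQ$, with $x^2>0$.
\begin{enumer ate}
\item\label{cone_pos} $a\cdot b\geq0$, with equality only if $a$ and $b$ are proportional and $a^2=0$.
\item\label{cone_upper} $a\cdot b\leq 2(x\cdot a)(x\cdot b)/x^2$.
\item\label{cone_tri} $\rho(a,c)\leq\rho(a,b)+\rho(b,c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a/\deg a=\ell-\xi_a$, where $\xi_a$ lies in the closed unit ball of the Euclidean space $\ell^\perp$. Then $\rho(a,b)^2=1-\langle\xi_a,\xi_b\rangle$, and (\ref{cone_pos}) is the Cauchy--Schwarz inequality. The same inequality gives (\ref{cone_upper}) for $x=\ell$. As the form is negative definite on $x^\perp$, the argument also applies with $x/\sqrt{x^2}$ in place of $\ell$. For (\ref{cone_tri}), complete $\xi_a,\xi_b,\xi_c$ to unit vectors by adding components in three new and mutually orthogonal directions. The distances between the resulting vectors are $\sqrt2$ times the corresponding values of $\rho$.
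\end{proof}

The \textit{simple roots} are $\alpha_0:=\ell-e_1-e_2-e_3$ and $\alpha_j:=e_j-e_{j+1}$, for $j\geq1$. They satisfy $\alpha_j^2=-2$, $\omega(\alpha_j)=0$, and $\alpha_i\cdot\alpha_j\in\{0,1\}$ for $i\neq j$. Let $s_j(x):=x+(x\cdot\alpha_j)\alpha_j$ be the associated reflections. For $j\geq1$ the reflection $s_j$ exchanges $e_j$ and $e_{j+1}$.
\begin{definition}
Let $W_0$ be the group generated by $s_0,s_1,\dots$. The \textit{infinite Weyl group} $W$ is generated by $s_0$ and by the group $\Sym(\mathbb{N})$ of all permutations of the $e_p$.
\end{definition}
The group $W$ preserves $\cZ$, the bilinear form, $\omega$ and $\cQ$. On any given vector, a permutation agrees with a finitely supported one. Consequently $W_0$ is normal in $W$, we have $W=W_0\Sym(\mathbb{N})$, and the two groups have the same orbits in $\cZ_\mathbb{R}$. Note also that every $w\in W$ sends all but finitely many of the $e_p$ to vectors of the form $e_q$.

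The \textit{fundamental weights} are
\[
\varpi_0:=\ell,\quad\varpi_1:=\ell-e_1,\quad\varpi_2:=2\ell-e_1-e_2,\quad\varpi_i:=3\ell-e_1-\dots-e_i\;\;(i\geq3).
\]
A direct computation shows that
\begin{equation}\label{eq_basis}
\varpi_i\cdot\alpha_j=\delta_{ij}\qquad\text{and}\qquad x=\sum_{i\geq0}(x\cdot\alpha_i)\,\varpi_i\quad\text{for all }x\in\cZ_\mathbb{R}.
\end{equation}
In particular, the weights form a basis of $\cZ$, and the simple roots are linearly independent.

\begin{lemma}\label{lemma_coxeter}
Write $w\in W_0$ as a shortest word in the $s_j$. If $s_i$ does not occur in it, then $w\varpi_i=\varpi_i$. Otherwise $w\varpi_i=\varpi_i+\sum_jn_j\alpha_j$, where all $n_j\geq0$ and $n_i\geq1$.
\end{lemma}
\begin{proof}
Let $w=s_{j_1}\cdots s_{j_m}$ and put $\beta_h:=s_{j_1}\cdots s_{j_{h-1}}\alpha_{j_h}$. On the span of the simple roots, the $s_j$ define the geometric representation of a Coxeter group. Since the word is reduced, every $\beta_h$ is a non-negative combination of simple roots (see~\cite[Theorem~5.4]{Hu90}). Telescoping gives
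\[
w\varpi_i-\varpi_i=\sum_{h=1}^m(\varpi_i\cdot\alpha_{j_h})\,\beta_h=\sum_{h\,:\,j_h=i}\beta_h.
\]
If $h$ is the first index with $j_h=i$, then the coefficient of $\alpha_i$ in $\beta_h$ is $1$.
\end{proof}

\begin{lemma}\label{lemma_orbits}
The following hold:
\begin{enumerate}
\item\label{orb_pos} $u\cdot e_p\geq0$ for all $u\in W\ell$ and $p\in\mathbb{N}$.
\item\label{orb_nine} The stabilizer of $\varpi_9$ in $W$ preserves $\cZ_9:=\mathbb{Z}\ell+\mathbb{Z}e_1+\dots+\mathbb{Z}e_9$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (\ref{orb_pos}), after a permutation we may assume that $p\geq4$ and $u\cdot e_q=0$ for all $q>p$. By Lemma~\ref{lemma_coxeter} we have $u=\ell+\sum_jn_j\alpha_j$ with $n_j\geq0$, and $u\cdot e_q=n_{q-1}-n_q$ for $q\geq4$. Since $n_q$ is eventually zero, we get $n_p=0$, and thus $u\cdot e_p=n_{p-1}\geq0$.

For (\ref{orb_nine}), write an element of the stabilizer as $w\pi$, where $w\in W_0$ and $\pi$ is a permutation fixing $1,\dots,9$. Then $w\varpi_9=\varpi_9$, so $w$ is a product of reflections $s_j$ with $j\neq9$ by Lemma~\ref{lemma_coxeter}. All of these preserve $\cZ_9$.
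\end{proof}

\subsection{Isolated classes}\label{sec_isolated}
The weights that lie in $\cQ$ are $\varpi_0,\dots,\varpi_9$. Their invariants are as follows:
\[
\begin{array}{c|cccccccccc}
i&0&1&2&3&4&5&6&7&8&9\\\hline
\deg\varpi_i&1&1&2&3&3&3&3&3&3&3\\
\varpi_i^2&1&0&2&6&5&4&3&2&1&0\\
\omega(\varpi_i)&3&2&4&6&5&4&3&2&1&0
\end{array}
\]
The last two rows show that their orbits are disjoint. We say that the classes in $W\varpi_i$ have \textit{type $i$}, and we put
\[
\cP:=W\varpi_0\sqcup\dots\sqcup W\varpi_9\subset\cZ\cap\cQ.
\]
The elements of $\cP$ are primitive in $\cZ$, so Lemma~\ref{lemma_cone}~(\ref{cone_pos}) yields
\begin{equation}\label{eq_integral}
c\cdot c'\geq1\quad\text{for all distinct }c,c'\in\cP.
\end{equation}

\begin{example}
In the geometric setting of Section~\ref{sec_bir}, the weights $\varpi_0$ and $\varpi_1$ are the classes of all lines and of the lines through a point. For points in general position, $\varpi_2$ maps the plane onto a quadric, and $\varpi_3,\dots,\varpi_8$ are anticanonical classes of del Pezzo surfaces. Lastly, $\varpi_9$ is the class of a cubic through nine points.
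\end{example}

\begin{definition}
Let $\eta:=115^{-2}$, and let $x\in\cQ$ with $x^2>0$. A class $c\in\cP$ is \textit{isolated at $x$} if $x\cdot c'\geq(1+\eta)\,x\cdot c$ for every other class $c'$ of the same type.
\end{definition}
At most one class of each type is isolated at $x$. The next result is the central estimate of the article.

\begin{proposition}\label{prop_isolated}
Let $x$ be a linear combination, with positive coefficients, of elements of $W\ell$. Then some $c\in\cP$ is isolated at $x$ and satisfies $x\cdot c\leq115\sqrt{x^2}$.
\end{proposition}
\begin{proof}
The statement is invariant under $W$. The degrees of the vectors $wx$ are combinations of finitely many fixed positive numbers with coefficients in $\mathbb{N}$. Hence they attain a minimum, and we may assume that it is $\deg x$. The numbers $m_p=x\cdot e_p$ are non-negative by Lemma~\ref{lemma_orbits}, so after a permutation $m_1\geq m_2\geq\dots\geq0$. Thus $a_j:=x\cdot\alpha_j\geq0$ for $j\geq1$. Moreover, $a_0:=x\cdot\alpha_0=\deg(s_0x)-\deg x\geq0$.

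Choose $i\leq9$ such that $a_i=\max\{a_0,\dots,a_9\}$. Since $\omega=3$ on $W\ell$, Eq.~\eqref{eq_basis} and the table above give
\[
0\leq\omega(x)=\sum_{j\leq9}\omega(\varpi_j)\,a_j-\sum_{j\geq10}(j-9)\,a_j\leq30\,a_i-\sum_{j\geq10}a_j.
\]
Therefore
\begin{equation}\label{eq_coefficient}
\sqrt{x^2}\leq\deg x\leq25\,a_i+3\sum_{j\geq10}a_j\leq115\,a_i.
\end{equation}

Next, $x\cdot\varpi_j\geq0$ for every $j$. For $j\leq9$ this holds because $\varpi_j\in\cQ$, while for $j\geq10$ we have $x\cdot\varpi_j=\omega(x)+\sum_{p>j}m_p$. It follows that
\[
x^2=\sum_ja_j\,(x\cdot\varpi_j)\geq a_i\,(x\cdot\varpi_i).
\]
Together with Eq.~\eqref{eq_coefficient}, this gives $x\cdot\varpi_i\leq115\sqrt{x^2}\leq115^2a_i$.

Finally, let $c'\neq\varpi_i$ be a class of type $i$. By Lemma~\ref{lemma_coxeter},
\[
x\cdot c'=x\cdot\varpi_i+\sum_jn_ja_j\geq x\cdot\varpi_i+a_i\geq(1+\eta)\,x\cdot\varpi_i.
\]
Hence $c:=\varpi_i$ is as required.
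\end{proof}

\section{Large scale geometry of Weyl group actions}\label{sec_large}
The goal of this section is Theorem~\ref{thm_weyl}, which passes from stabilizers to the whole group for any action through $W$. We first give the orbit $W\ell$ a metric of finite asymptotic dimension, and then study the preimages of its balls under the orbit map.

\subsection{A metric on the orbit}\label{sec_metric}
With the hyperbolic metric $\operatorname{arcosh}(u\cdot v)$, the sets $\{u\mid u\cdot c\leq D\}$, for $c\in\cP$, are balls or horoballs. We modify this metric by shrinking the intersections of these sets with annuli centered at $\ell$. The result is not $W$-invariant, but this will cause no harm.
\begin{definition}
Let $D\geq1$. Two classes $u,v\in W\ell$ are \textit{$D$-linked} if
\[
D^{-1}\leq\frac{\deg u}{\deg v}\leq D
\]
and there is $c\in\cP$ with $u\cdot c\leq D$ and $v\cdot c\leq D$. Let $d_Y(u,v)$ be the infimum of $D_1+\dots+D_m$ over all chains $u=u_0,\dots,u_m=v$, with $m\geq0$, in which $u_{j-1}$ and $u_j$ are $D_j$-linked. We put $Y:=(W\ell,d_Y)$.
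\end{definition}
Taking $c=u$ and using Lemma~\ref{lemma_cone}~(\ref{cone_upper}) to compare the degrees, we see that
\begin{equation}\label{eq_lipschitz}
d_Y(u,v)\leq2\,u\cdot v\quad\text{for all }u,v\in W\ell.
\end{equation}
Thus $d_Y$ is a metric. Observe also that, for $r\in\mathbb{N}$, points at distance at most $r$ are joined by a chain of at most $r$ steps, each of them $(r+1)$-linked. The degrees of any two members of such a chain differ by a factor of at most
\[
L_r:=(r+1)^r.
\]

Given $u\in W\ell$ and $1\leq t\leq\deg u$, consider the vector
\[
x_{u,t}:=\frac{1}{t}\,\ell+\frac{t}{\deg u}\,u.
\]
Up to scaling, it lies on the hyperbolic geodesic from $\ell$ to $u$, at distance roughly $\log t$ from $\ell$. Its square is $t^{-2}+2+(t/\deg u)^2$, which belongs to $[2,4]$.
\begin{definition}
Among the classes isolated at $x_{u,t}$, choose one whose product with $x_{u,t}$ is smallest. We denote it by $c(u,t)$ and call it the \textit{approximant} of $u$ at scale $t$.
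\end{definition}

\begin{lemma}\label{lemma_approximant}
Let $u,v\in W\ell$ and $1\leq t\leq\min\{\deg u,\deg v\}$.
\begin{enumerate}
\item\label{app_bound} The approximant exists, and $x_{u,t}\cdot c(u,t)\leq230$.
\item\label{app_cusp} If $f\in\cP$ satisfies $x_{u,t}\cdot f\leq1/2$, then $f=c(u,t)$.
\item\label{app_back} $u\cdot c\leq(\deg u/t)\,(x_{u,t}\cdot c)$ for all $c\in\cP$.
\item\label{app_compare} $x_{u,t}\cdot c\leq e^{2t\rho(u,v)}\,(x_{v,t}\cdot c)$ for all $c\in\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (\ref{app_bound}) is Proposition~\ref{prop_isolated}, and (\ref{app_back}) follows from $\ell\cdot c>0$. For (\ref{app_cusp}), put $x:=x_{u,t}$ and let $c\in\cP\setminus\{f\}$. As $x^2\geq2$, Eq.~\eqref{eq_integral} and Lemma~\ref{lemma_cone}~(\ref{cone_upper}) give $1\leq(x\cdot f)(x\cdot c)$, so $x\cdot c\geq2$. Hence $f$ is isolated at $x$, and it is the unique minimizer of the product with $x$ on $\cP$.

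For (\ref{app_compare}), note that
\[
x_{u,t}\cdot c=\frac{\deg c}{t}\,\big(1+t^2\rho(u,c)^2\big).
\]
Put $b:=t\rho(v,c)$ and $\varepsilon:=t\rho(u,v)$. By Lemma~\ref{lemma_cone}~(\ref{cone_tri}) we have $t\rho(u,c)\leq b+\varepsilon$, and the claim follows from $1+(b+\varepsilon)^2\leq(1+\varepsilon)^2(1+b^2)$.
\end{proof}

Well below the degree of $u$, the approximants are stable under bounded changes of $u$. To make this precise, fix $\kappa:=(1+\eta)^{1/3}\in(1,2)$.
\begin{lemma}\label{lemma_stable}
For every $r\in\mathbb{N}$ there is $M_r\geq L_r$ with the following property. Let $d_Y(u,v)\leq r$ and $1\leq t\leq\deg u/M_r$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $\kappa^{-1}\,x_{u,t}\cdot c\leq x_{v,t}\cdot c\leq\kappa\,x_{u,t}\cdot c$ for all $c\in\cP$.
\item[(b)] $c(u,t)=c(v,t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $D:=r+1$. Choose $N\geq8D$ such that $\exp\big(4r\sqrt{8D/N}\big)\leq\kappa$, and let $M_r:=NL_r$. Take a chain $u=u_0,\dots,u_m=v$ with $m\leq r$, and classes $c_j\in\cP$ such that $u_{j-1}\cdot c_j\leq D$ and $u_j\cdot c_j\leq D$. All the $u_j$ have degree at least $Nt$. Write $x_j:=x_{u_j,t}$.

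Call the $j$-th step \textit{deep} if $\deg c_j\leq t/8$. In this case
\begin{equation}\label{eq_deep}
\max\{x_{j-1}\cdot c_j,\;x_j\cdot c_j\}\leq\frac18+\frac DN\leq\frac14.
\end{equation}
If the step is not deep, then $\rho(u_{j-1},c_j)^2$ and $\rho(u_j,c_j)^2$ are at most $8D/(Nt^2)$, and so $t\rho(u_{j-1},u_j)\leq2\sqrt{8D/N}$. By Lemma~\ref{lemma_approximant}~(\ref{app_compare}), along a run of steps that are not deep each product $x_j\cdot c$ changes by a factor of at most $\kappa$. In particular, (a) holds if no step is deep.

Suppose now that the $j$-th step is deep. By Eq.~\eqref{eq_deep}, we have $x_h\cdot c_j\leq\kappa/4\leq1/2$ whenever $u_h$ is an endpoint of this step, or is joined to one by a run of steps that are not deep. For all these indices $c(u_h,t)=c_j$, by Lemma~\ref{lemma_approximant}~(\ref{app_cusp}). If there is at least one deep step, then every step is either deep or lies in a run adjacent to a deep one. Hence the approximant is constant along the chain, and (b) holds.
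\end{proof}

\begin{proposition}\label{prop_Y}
The space $Y$ has the following properties:
\begin{enumerate}
\item\label{Y_dim} $\asdim Y\leq10$.
\item\label{Y_balls} For every $r\in\mathbb{N}$ there is $D$ such that each ball of radius $r$ in $Y$ is contained in $\{v\mid v\cdot c\leq D\}$ for some $c\in\cP$.
\end{enumerate}
\end{proposition}
\begin{proof}
(\ref{Y_dim}) The map $Y\to\mathbb{R}$ given by $u\mapsto\log\deg u$ is $1$-Lipschitz. By Theorem~\ref{thm_perm}~(\ref{perm_fib}), it suffices to show that, for each fixed $C\geq1$, the annuli
\[
Y_T:=\{u\in Y\mid T\leq\deg u\leq CT\},\qquad T\geq1,
\]
form a family of asymptotic dimension at most $9$.

Fix $r\in\mathbb{N}$. If $T<M_r$, then any two points of $Y_T$ are $CM_r$-linked, using $c=\ell$. Otherwise put $t:=T/M_r$, and partition $Y_T$ into the sets
\[
Y_{T,c}:=\{u\in Y_T\mid c(u,t)=c\},\qquad c\in\cP.
\]
By Lemma~\ref{lemma_approximant}, every $u\in Y_{T,c}$ satisfies $u\cdot c\leq230\,CM_r$. Hence $Y_{T,c}$ has diameter at most $230\,CM_r$.

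As there are ten types, it remains to see that the sets indexed by classes of one type are $r$-disjoint. Suppose that $u\in Y_{T,c}$ and $v\in Y_{T,c'}$ satisfy $d_Y(u,v)\leq r$, where $c\neq c'$ have the same type. Then alternative (a) of Lemma~\ref{lemma_stable} holds. Since $c$ is isolated at $x_{u,t}$ and $c'$ is isolated at $x_{v,t}$, we get
\[
(1+\eta)\,x_{u,t}\cdot c\leq x_{u,t}\cdot c'\leq\kappa\,x_{v,t}\cdot c'\leq\kappa\,x_{v,t}\cdot c\leq\kappa^2\,x_{u,t}\cdot c.
\]
This is impossible, because $x_{u,t}\cdot c>0$ and $\kappa^2<1+\eta$.

(\ref{Y_balls}) Let $v\in B_r(u)$. If $\deg u<M_r$, then $v\cdot\ell\leq L_rM_r$. Otherwise put $t:=\deg u/M_r$ and $c:=c(u,t)$. In both alternatives of Lemma~\ref{lemma_stable} we have $x_{v,t}\cdot c\leq460$. Therefore $v\cdot c\leq460\,L_rM_r$, by Lemma~\ref{lemma_approximant}~(\ref{app_back}).
\end{proof}

\subsection{Classes of bounded degree}\label{sec_bounded}
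Let $\Gamma$ be a group with a finite symmetric generating set $K$, acting on $\cZ$ through a homomorphism $\Gamma\to W$. In view of Proposition~\ref{prop_Y}~(\ref{Y_balls}), we need to understand the sets
\[
\Gamma(c,D):=\{g\in\Gamma\mid g\ell\cdot c\leq D\}=\{g\in\Gamma\mid\deg(g^{-1}c)\leq D\}.
\]
There are infinitely many classes of bounded degree, so these sets need not lie near cosets of stabilizers. However, the class $g^{-1}c$ involves boundedly many of the $e_p$, and those with $p$ far out are merely permuted by the generators. We will erase them. The resulting classes belong to
\[
\cA:=\cP\cup\{a\in\cZ\cap\cQ\mid a^2>0\}.
\]
As before, $\bP$ stands either for FDC or for $\asdim\leq n$.

\begin{proposition}\label{prop_fibres}
Suppose that $\Gamma_a$ has $\bP$ for every $a\in\cA$. Then, for every $D\in\mathbb{N}$, the family $\{\Gamma(c,D)\}_{c\in\cP}$ has $\bP$.
\end{proposition}
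\begin{proof}
We first measure how far out an index is. Choose a finite set $E\subset\mathbb{N}$ such that, for $p\notin E$ and $s\in K$, the class $se_p$ has the form $e_q$. Join $p$ and $q$ by an edge whenever $se_p=e_q$ for some $s\in K$. This defines a locally finite graph on $\mathbb{N}$, whose path distance (possibly infinite) we denote by $\operatorname{dist}$. Put $h_0(q):=0$ for $q\in E$ and $h_0(q):=q$ otherwise, and let
\[
h(p):=\min_{q\in\mathbb{N}}\big(h_0(q)+\operatorname{dist}(p,q)\big).
\]
The function $h$ vanishes on $E$, changes by at most $1$ along edges, and has finite sublevel sets.

For $c\in\cP$, $g\in\Gamma$ and $\theta\geq0$ consider the finite set
\[
J^c_\theta(g):=\{ge_p\mid h(p)>\theta\text{ and }c\cdot ge_p\neq0\}\subset\cZ.
\]
Suppose that $h(p)>\theta+1$ and $s\in K$. Then $p\notin E$, so $s^{-1}e_p=e_q$ for some $q$ with $h(q)>\theta$, and $ge_p=(gs)e_q$. Thus $J^c_{\theta+1}(g)\subset J^c_\theta(gs)$. By iteration, for all $r\in\mathbb{N}$,
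\begin{equation}\label{eq_transport}
J^c_{\theta+r}(g)\subset J^c_\theta(g')\quad\text{whenever }d(g,g')\leq r.
\end{equation}

We claim that, for each fixed $\theta$, the sets
\[
Z^c_{J,\theta}:=\{g\in\Gamma(c,D)\mid J^c_\theta(g)=J\},\qquad c\in\cP,\quad J\subset\cZ\text{ finite},
\]
form a family with $\bP$. Put $c_J:=c+\sum_{e\in J}(c\cdot e)\,e$. If $g\in Z^c_{J,\theta}$ and $g^{-1}c=d\ell-\sum_pm_pe_p$, then
\[
g^{-1}c_J=d\ell-\sum_{h(p)\leq\theta}m_pe_p.
\]
This class lies in $\cP$ if $J$ is empty, and has positive square otherwise. It therefore belongs to the set $A$ of classes in $\cA$ that have degree at most $D$ and involve only the $e_p$ with $h(p)\leq\theta$. The set $A$ is finite and does not depend on $c$ or $J$.

Choose a finite set $H\subset\Gamma$ such that any two elements of $A$ in the same $\Gamma$-orbit are related by an element of $H$, in either order. Fix $g_0\in Z^c_{J,\theta}$ and put $a:=g_0^{-1}c_J$. For $g\in Z^c_{J,\theta}$ there is $b\in H$ with $bg^{-1}c_J=a$, and then $g_0^{-1}gb^{-1}$ fixes $a$. Hence $Z^c_{J,\theta}\subset g_0\Gamma_aH$. Each of the finitely many spaces $\Gamma_aH$, for $a\in A$, is coarsely equivalent to $\Gamma_a$. The claim now follows from Theorem~\ref{thm_perm}~(\ref{perm_sub}).

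Finally, let
\[
X^c_{j,\theta}:=\{g\in\Gamma(c,D)\mid|J^c_\theta(g)|\leq j\}=\bigcup_{|J|\leq j}Z^c_{J,\theta}.
\]
We show by induction on $j$ that $\{X^c_{j,\theta}\}_{c\in\cP}$ has $\bP$ for every $\theta$. The case $j=0$ is contained in the claim. Let $j\geq1$ and $r\in\mathbb{N}$, and put
\[
X^c(r):=X^c_{j,\theta}\cap X^c_{j-1,\theta+r}.
\]
These sets form a family with $\bP$ by the induction hypothesis. If $g\in X^c_{j,\theta}\setminus X^c(r)$, then the sets $J^c_{\theta+r}(g)\subset J^c_\theta(g)$ coincide and have exactly $j$ elements. By Eq.~\eqref{eq_transport}, every $g'\in X^c_{j,\theta}$ with $d(g,g')\leq r$ then satisfies $J^c_\theta(g')=J^c_\theta(g)$. Hence the sets $Z^c_{J,\theta}\setminus X^c(r)$, for $|J|\leq j$, are $r$-disjoint, and Theorem~\ref{thm_perm}~(\ref{perm_union}) completes the induction.

A class in $\cP$ of degree at most $D$ satisfies $\sum_pm_p^2\leq D^2$. Thus $\Gamma(c,D)=X^c_{D^2,0}$, which finishes the proof.
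\end{proof}

\begin{theorem}\label{thm_weyl}
Let $\Gamma$ be a finitely generated group acting on $\cZ$ through a homomorphism $\Gamma\to W$.
\begin{enumerate}
\item\label{weyl_fdc} If $\Gamma_a$ has FDC for every $a\in\cA$, then so does $\Gamma$.
\item\label{weyl_asdim} If $\asdim\Gamma_a\leq n$ for every $a\in\cA$, then $\asdim\Gamma\leq n+10$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Eq.~\eqref{eq_lipschitz} we have $d_Y(g\ell,gs\ell)\leq2\deg(s\ell)$ for $s\in K$, so the orbit map $\Gamma\to Y$ is Lipschitz. By Propositions~\ref{prop_Y}~(\ref{Y_balls}) and~\ref{prop_fibres}, the preimages of the balls of a given radius form a family with FDC in the first case, and with $\asdim\leq n$ in the second. Since $\asdim Y\leq10$, both statements follow from parts (\ref{perm_fib}) and (\ref{perm_fad}) of Theorem~\ref{thm_perm}.
\end{proof}

\section{Birational transformations}\label{sec_bir}
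We now apply Theorem~\ref{thm_weyl} to surfaces. If $X$ is a variety over $k$ with function field $F$, then $\Bir(X)\cong\Aut(F/k)$. The following lemma lets us assume that $k$ is algebraically closed, and settles the case of curves.
\begin{lemma}\label{lemma_fields}
Let $F/k$ be a finitely generated field extension.
\begin{enumerate}
\item\label{fields_closed} A finite index subgroup of $\Aut(F/k)$ embeds into $\Aut(F'/\bar k)$, where $F'/\bar k$ is finitely generated and has the same transcendence degree.
\item\label{fields_curves} If this degree is at most $1$, then every countable subgroup of $\Aut(F/k)$ has FDC.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $R:=F\otimes_k\bar k$ is Noetherian, being a localization of a finitely generated $\bar k$-algebra, and it is integral over $F$. Hence it has finitely many prime ideals, all of them maximal. Fix one of them, say $\mathfrak{p}$, and put $F':=R/\mathfrak{p}$. The stabilizer of $\mathfrak{p}$ in $\Aut(F/k)$ has finite index, and it acts faithfully on $F'$ because $F\subset F'$. This proves (\ref{fields_closed}).

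Over $\bar k$, the automorphism group of a smooth projective curve is $\mathrm{PGL}_2(\bar k)$, virtually abelian or finite, according to the genus. Thus (\ref{fields_curves}) follows from Theorems~\ref{thm_linear} and~\ref{thm_groups}.
\end{proof}

\subsection{The Cremona group}\label{sec_cremona}
A finitely generated subgroup of the Cremona group is defined over a finitely generated field. We may therefore assume in this subsection that $k$ is countable and algebraically closed.

We recall the Picard--Manin construction (see~\cite{Ma86,C11,BC16}). A \textit{model} is a smooth projective surface $X$ with a birational morphism to $\mathbb{P}^2$. The groups $\Pic(X)$ form a direct system under pull-back, which preserves intersection numbers. The limit has an orthogonal basis consisting of the class $\ell$ of a line and the classes $e_p$ of the total exceptional divisors. Here $p$ runs over the countable set of points of $\mathbb{P}^2$, including the infinitely near ones. We enumerate these points, starting with the three coordinate points, and in this way identify the limit with $\cZ$. Then $\omega(c)=-K_X\cdot c$ for $c\in\Pic(X)$, where $K_X$ is the canonical class.

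Given $g\in\Cr_2(k)$ and $c\in\Pic(X)$, choose a model $X'$ on which $g^{-1}$ induces a morphism $\gamma\colon X'\to X$, and put $gc:=\gamma^*c$. This defines an isometric action on $\cZ$, and $g\ell\cdot\ell$ is the degree of $g$.

\begin{lemma}\label{lemma_into_W}
The action of $\Cr_2(k)$ on $\cZ$ factors through $W$.
\end{lemma}
\begin{proof}
By the Noether--Castelnuovo theorem, $\Cr_2(k)$ is generated by $\mathrm{PGL}_3(k)$ and the involution $[x:y:z]\mapsto[yz:xz:xy]$. Linear maps fix $\ell$ and permute the $e_p$. The involution lifts to an automorphism of the blow-up of the three coordinate points. It acts as $s_0$ on $\ell,e_1,e_2,e_3$, and permutes the remaining $e_p$.
\end{proof}

\begin{proposition}\label{prop_stabilizers}
For every $a\in\cA$, the stabilizer $G$ of $a$ in $\Cr_2(k)$ has FDC and contains no loxodromic element.
\end{proposition}
\begin{proof}
Suppose first that $a^2>0$ or that $a$ has type $1$. Choose a model $X$ with $a\in\Pic(X)$, and a divisor $\Delta$ in the class $ma$, where $m\in\mathbb{N}$. Since $\ell$ is nef and $(K_X-\Delta)\cdot\ell<0$, the divisor $K_X-\Delta$ has no sections. The Riemann--Roch theorem then gives
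\[
\dim H^0(X,\Delta)\geq1+\tfrac12\big(m^2a^2+m\,\omega(a)\big).
\]
Classes of type $1$ have $\omega(a)=2$, so in both cases we can fix $m$ such that the right hand side is at least $2$. We regard $V:=H^0(X,\Delta)$ as a finite dimensional subspace of $F:=k(\mathbb{P}^2)$.

Let $g\in G$. On a suitable model, the pull-backs of $\Delta$ under the identity and under $g^{-1}$ are linearly equivalent. Pull-back by a birational morphism of smooth projective surfaces does not change spaces of sections, so $gV=\psi_gV$ for some $\psi_g\in F^\times$. A function that multiplies $V$ into itself is algebraic over $k$, and hence constant. Thus $\psi_g$ is unique up to a scalar, and
\[
G\to\mathrm{PGL}(V),\qquad g\mapsto[\psi_g^{-1}g|_V],
\]
is a homomorphism. Its kernel fixes the quotient $\tau$ of two linearly independent elements of $V$, so it is contained in $\Aut(F/k(\tau))$. The kernel has FDC by Lemma~\ref{lemma_fields}~(\ref{fields_curves}), and the image has FDC by Theorem~\ref{thm_linear}. Hence so does $G$.

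It remains to consider a class $a=w\varpi_9$, with $w\in W$. By Lemma~\ref{lemma_orbits}~(\ref{orb_nine}), the group $G$ acts on $w\cZ_9\cong\mathbb{Z}^{10}$. The image of this action is linear. Its kernel fixes the class $w\ell$, and so has FDC by the previous case. Thus $G$ has FDC.

For the last assertion, note that the form is negative semidefinite on $a^\perp$. Hence $\|y\|:=\sqrt{-y^2}$ is a $G$-invariant seminorm on $a^\perp$. For $g\in G$ we have $g\ell-\ell\in a^\perp$, and therefore $\|g^j\ell-\ell\|\leq j\,\|g\ell-\ell\|$. As $\|g^j\ell-\ell\|^2=2\deg(g^j)-2$, the degrees grow at most quadratically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm_asdim}]
By Theorem~\ref{thm_groups} we may assume that $\Gamma$ is finitely generated, and then that $k$ is countable and algebraically closed. The stabilizers $\Gamma_a$, for $a\in\cA$, contain no loxodromic element by Proposition~\ref{prop_stabilizers}. Now apply Lemma~\ref{lemma_into_W} and Theorem~\ref{thm_weyl}~(\ref{weyl_asdim}).
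\end{proof}

\subsection{Arbitrary surfaces}\label{sec_surfaces}
The remaining surfaces are handled by their birational classification, which is valid in every characteristic (see~\cite{Ba01}).
\begin{proof}[Proof of Theorem~\ref{introthm_fdc}]
By Theorem~\ref{thm_groups} and Lemma~\ref{lemma_fields}, we may assume that $k$ is algebraically closed, that $X$ is a smooth projective surface, and that $\Gamma\subset\Bir(X)$ is finitely generated. There are three cases.

If $X$ is rational, then $\Gamma$ has FDC by Lemma~\ref{lemma_into_W}, Proposition~\ref{prop_stabilizers} and Theorem~\ref{thm_weyl}~(\ref{weyl_fdc}).

Suppose that $X$ is birational to $C\times\mathbb{P}^1$, where $C$ has positive genus. Every rational map from $\mathbb{P}^1$ to $C$ is constant, so $\Gamma$ preserves the subfield $k(C)\subset k(X)$. Both the image and the kernel of its action on $k(C)$ have FDC by Lemma~\ref{lemma_fields}~(\ref{fields_curves}), and hence so does $\Gamma$.

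Otherwise $X$ has a unique minimal model $X_0$, and $\Bir(X)=\Aut(X_0)$. This group acts on the lattice of divisors modulo numerical equivalence, which has finite rank. The kernel of the action is the group of $k$-points of a group scheme of finite type (see~\cite{Br18}). By Chevalley's structure theorem, it has a finite index subgroup with a linear normal subgroup and abelian quotient. Theorems~\ref{thm_linear} and~\ref{thm_groups} show again that $\Gamma$ has FDC.

Finally, $C_r^*(\Bir(X))$ is the closure of the directed union of the reduced C*-algebras of the finitely generated subgroups. These are exact, and hence so is $C_r^*(\Bir(X))$.
\end{proof}

\subsection{Inverse semigroups of partial isomorphisms}\label{sec_invsem}
Let $S$ be an inverse semigroup with a finite symmetric generating set $K$. Its $\mathcal{L}$-classes are the fibers of the map $s\mapsto s^*s$. Each of them is the vertex set of a \textit{Sch\"utzenberger graph}, in which $s$ and $s'$ are adjacent when $s'\in Ks$. The maximal group image $G(S)$ identifies $s$ and $s'$ when $se=s'e$ for some idempotent $e$, and $S$ is \textit{E-unitary} if the quotient map is injective on every $\mathcal{L}$-class. We use the following result from~\cite[Sections~3.2, 4.2 and~4.3]{LM21}: if $S$ is E-unitary and $G(S)$ has property A, then $\Lambda_S$ has property A, the algebra $C_u^*(\Lambda_S)$ is nuclear, and $C_r^*(S)$ is exact.

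\begin{proof}[Proof of Theorem~\ref{introthm_invsem}]
Let $X$ be the variety, and let $\beta\colon S\to\Bir(X)$ be the natural homomorphism. Since $X$ is reduced and separated, an element of $S$ is determined by its domain and the birational map that it defines. Hence $\beta$ is injective on $\mathcal{L}$-classes. If $\beta(s)=\beta(s')$, then this gives $se=s'e$ for $e:=s^*s\,s'^*s'$. Therefore $G(S)\cong\beta(S)$ and $S$ is E-unitary. By Theorem~\ref{introthm_fdc}, the group $G(S)$ has FDC, and the result just quoted applies.

It remains to prove FDC for the family of Sch\"utzenberger graphs. The map $s\mapsto\beta(s)^{-1}$ sends each of them injectively into $G(S)$, and it is $1$-Lipschitz for the word metric given by $\beta(K)$. The preimages of the balls of a fixed radius thus have at most $N$ points, for some $N$. A space with at most $N$ points is an $r$-disjoint union of sets of diameter at most $Nr$. Hence these preimages form a family with FDC, and Theorem~\ref{thm_perm}~(\ref{perm_fib}) applies.
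\end{proof}

We end with a comment on higher dimensions.
\begin{remark}
Since Theorem~\ref{introthm_fdc} holds over arbitrary fields, it can be iterated. Let $F/k$ be finitely generated, and let a countable group $\Gamma\subset\Aut(F/k)$ preserve a chain of subfields $k=F_0\subset\dots\subset F_m=F$ whose steps have transcendence degree at most $2$. Then $\Gamma$ has FDC. This covers, for instance, the countable groups of birational transformations of a threefold that preserve a fibration over a curve or a surface. Our method says nothing beyond this case, as it relies on the invariant intersection form of a surface. We leave open the following question.
\begin{itemize}
\item[\textbf{Q:}] Is the group $\Bir(\mathbb{P}^n_\mathbb{C})$ exact for $n\geq3$?
\end{itemize}
\end{remark}

\begin{thebibliography}{99}
\bibitem{A16} C.~Anantharaman-Delaroche, \textit{Some remarks about the weak containment property for groupoids and semigroups}, arXiv:1604.01724.
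\bibitem{Ba01} L.~B\u{a}descu, \textit{Algebraic Surfaces}, Universitext, Springer, 2001.
\bibitem{BD08} G.~Bell and A.~Dranishnikov, \textit{Asymptotic dimension}, Topology Appl. \textbf{155} (2008) 1265--1296.
\bibitem{BF08} G.~Bell and K.~Fujiwara, \textit{The asymptotic dimension of a curve graph is finite}, J. Lond. Math. Soc. \textbf{77} (2008) 33--50.
\bibitem{BGH22} M.~Bestvina, V.~Guirardel and C.~Horbez, \textit{Boundary amenability of $\mathrm{Out}(F_N)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022) 1379--1431.
\bibitem{BC16} J.~Blanc and S.~Cantat, \textit{Dynamical degrees of birational transformations of projective surfaces}, J. Amer. Math. Soc. \textbf{29} (2016) 415--471.
\bibitem{Br18} M.~Brion, \textit{Notes on automorphism groups of projective varieties}, lecture notes, 2018.
\bibitem{BDLM08} N.~Brodskiy, J.~Dydak, M.~Levin and A.~Mitra, \textit{A Hurewicz theorem for the Assouad--Nagata dimension}, J. Lond. Math. Soc. \textbf{77} (2008) 741--756.
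\bibitem{BO08} N.~P.~Brown and N.~Ozawa, \textit{C*-Algebras and Finite-Dimensional Approximations}, American Mathematical Society, 2008.
\bibitem{C11} S.~Cantat, \textit{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. \textbf{174} (2011) 299--340.
\bibitem{CL13} S.~Cantat and S.~Lamy, \textit{Normal subgroups in the Cremona group} (with an appendix by Y.~de~Cornulier), Acta Math. \textbf{210} (2013) 31--94.
\bibitem{Co17} Y.~Cornulier, \textit{Nonlinearity of some subgroups of the planar Cremona group}, arXiv:1701.00275.
\bibitem{G93} M.~Gromov, \textit{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. \textbf{182}, Cambridge University Press, 1993.
\bibitem{G03} M.~Gromov, \textit{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003) 73--146.
\bibitem{Gu14} E.~Guentner, \textit{Permanence in coarse geometry}, in Recent Progress in General Topology III, Atlantis Press, 2014, 507--533.
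\bibitem{GHW05} E.~Guentner, N.~Higson and S.~Weinberger, \textit{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{101} (2005) 243--268.
\bibitem{GTY12} E.~Guentner, R.~Tessera and G.~Yu, \textit{A notion of geometric complexity and its application to topological rigidity}, Invent. Math. \textbf{189} (2012) 315--357.
\bibitem{GTY13} E.~Guentner, R.~Tessera and G.~Yu, \textit{Discrete groups with finite decomposition complexity}, Groups Geom. Dyn. \textbf{7} (2013) 377--402.
\bibitem{Ha09} U.~Hamenst\"adt, \textit{Geometry of the mapping class groups I: Boundary amenability}, Invent. Math. \textbf{175} (2009) 545--609.
\bibitem{Hi00} N.~Higson, \textit{Bivariant K-theory and the Novikov conjecture}, Geom. Funct. Anal. \textbf{10} (2000) 563--581.
\bibitem{Hu90} J.~E.~Humphreys, \textit{Reflection Groups and Coxeter Groups}, Cambridge University Press, 1990.
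\bibitem{Ki08} Y.~Kida, \textit{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. \textbf{196} (2008), no.~916.
\bibitem{LM21} F.~Lled\'o and D.~Mart\'inez, \textit{The uniform Roe algebra of an inverse semigroup}, J. Math. Anal. Appl. \textbf{499} (2021) 124996.
\bibitem{Lo19} A.~Lonjou, \textit{Pavage de Vorono\"{\i} associ\'e au groupe de Cremona}, Publ. Mat. \textbf{63} (2019) 521--599.
\bibitem{LU21} A.~Lonjou and C.~Urech, \textit{Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. \textbf{170} (2021) 3703--3743.
\bibitem{Ma86} Yu.~I.~Manin, \textit{Cubic Forms}, second edition, North-Holland, 1986.
\bibitem{Os20} D.~Osajda, \textit{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020) 159--191.
\bibitem{Osi05} D.~Osin, \textit{Asymptotic dimension of relatively hyperbolic groups}, Int. Math. Res. Not. (2005) 2143--2161.
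\bibitem{Oz00} N.~Ozawa, \textit{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000) 691--695.
\bibitem{P26} J.~W.~Peteranderl, \textit{Linear isoperimetric inequalities in cocompact Hadamard spaces}, arXiv:2612.22848.
\bibitem{Ro05} J.~Roe, \textit{Hyperbolic groups have finite asymptotic dimension}, Proc. Amer. Math. Soc. \textbf{133} (2005) 2489--2490.
\end{thebibliography}

\end{document}
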